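\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cV}{\mathcal V}
\newcommand{\cN}{\mathcal N}
\newcommand{\sD}{\mathscr D}
\newcommand{\Num}{\mathsf N}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\e}{\mathrm e}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Unique continuation with the sharp cardinality]{Quantitative Unique Continuation on $\Z^n$\\ with the Sharp Cardinality}
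\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve a Schr\"odinger equation with bounded potential in the cube of radius $L$ in $\Z^n$, $n\ge3$. We prove that $|u|\ge \e^{-CL\log L}|u(0)|$ on at least $cL^{\lceil n/2\rceil}$ sites. This number has the optimal order. For $n=3,4$ we obtain it at the threshold $\e^{-CL}|u(0)|$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Quantitative unique continuation (QUC) asks how small a nonzero solution of an equation can be, and on how large a set. It entered the theory of Anderson--Bernoulli localization through the work of Bourgain and Kenig \cite{BK05} in the continuum. On the lattice, a solution of
\[
 \Delta_{\Z^n}u=Vu,\qquad \|V\|_\infty\le K,
\]
can vanish at most sites. One therefore looks for lower bounds on
\[
 \cN(\lambda):=\#\{x\in Q_L:|u(x)|\ge \e^{-\lambda}|u(0)|\},\qquad Q_L=[-L,L]^n\cap\Z^n,
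\]
with $\lambda$ as small as possible. In this introduction, constants may depend on $n$ and $K$.

For $n=2$, a solution can be supported on a diagonal line \cite{Jit07}. Stronger conclusions hold for harmonic functions, by Buhovsky, Logunov, Malinnikova and Sodin \cite{BLMS}, and for random potentials, by Ding and Smart \cite{DS20}.

For $n=3$, Li and Zhang \cite{LZ22} proved $\cN(CL^3)\ge cL^2/\log L$. They deduced that $\cN(CL)\ge L^p$ for some $p>3/2$, which is the estimate behind their localization theorem, and remarked that the power $3/2$ should not be optimal.

For general $n$, Krymskii \cite{Kry24} bounded the dimension of the support from below by $\log_2n-7$. Li \cite{Li26a} gave solutions supported on $O(L^{\lceil n/2\rceil})$ sites and conjectured that this order is minimal. He then proved the analogous support bound on the simplex lattice by a Pascal uncertainty principle \cite{Li26b}. Wang \cite{Wang26} obtained support bounds for harmonic functions. The closest earlier work is that of Liu, Shi and Zhang, who made Li's method quantitative and proved \cite[Theorem 2.4]{LSZ}
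\begin{equation}\label{eq:LSZ}
 \cN(CL^2)\ge c\,\frac{L^{\lceil n/2\rceil}}{\log L}.
\end{equation}
Li, Liu and Zhang \cite{LLZ} have since proved localization in every dimension by a probabilistic QUC. They note that bringing the exponent $2$ in \eqref{eq:LSZ} close to $1$ appears difficult with the methods of \cite{Li26b,LSZ}.

We improve both the threshold and the cardinality in \eqref{eq:LSZ}. For every bounded potential we prove
\begin{align*}
 \cN(CL\log L)&\ge cL^{\lceil n/2\rceil} &&(n\ge3),\\
 \cN(CL)&\ge cL^{\lceil n/2\rceil} &&(n=3,4),\\
 \cN(CL)&\ge cL^{\lceil n/2\rceil}(\log L)^{1-\lceil n/2\rceil} &&(n\ge5).
\end{align*}
For $n=3$ the threshold and the cardinality are both optimal.

As in \cite{LSZ}, we expand $\ell^1$-spheres about a center, reduce each sphere to simplices, and average over the center. In \cite{LSZ} a sphere is useful only if $u$ jumps across it by a factor exponential in its radius. This is the source of the threshold $\e^{-CL^2}$. We make use of every jump larger than a fixed power of $L$. Roughly speaking, a jump of size $L^{CR}$ produces $(L/R)^{n/2}$ boxes of side $R$, each containing $R^{\lceil n/2\rceil}$ large values. The boxes come from an uncertainty principle in Fock space together with a convexity argument. The values inside a box come from the shell estimate of \cite{LSZ}. For $n=3,4$ we use a different argument, based on the cone property of \cite{LZ22} and a covering lemma.

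\section{Main results}

Throughout, $n\ge3$, $q=\lceil n/2\rceil$, $\N=\{0,1,2,\dots\}$, and $L$ is an integer.

\subsection{An averaged QUC on the simplex lattice}
Let $\Delta_N^{(n)}=\{b\in\N^n:|b|=N\}$, where $|b|=\sum_ib_i$. For $g:\Delta_N^{(n)}\to\C$ put
\[
 Dg(\beta)=\sum_{i=1}^ng(\beta+e_i),\qquad \beta\in\Delta^{(n)}_{N-1}.
\]
If $N=0$, all norms of $Dg$ are $0$. For $\xi\in[0,1]^n$ we use the weights and norms
\[
 \mu_\xi(b)=\frac{\e^{-\xi\cdot b}}{\sqrt{b!}},\qquad \|g\|_\xi=\max_b|g(b)|\mu_\xi(b).
\]

\begin{thm}\label{thm:simplex}
There is $B=B(n)\ge1$ with the following property. For every $L\ge8$ there is $\omega:\N^n\to[0,\infty)$ with $\sum_b\omega(b)\lesssim L^{n-q+1}$ such that, for all $N\le L$ and all nonzero $g:\Delta_N^{(n)}\to\C$,
\begin{equation}\label{eq:simplex}
 \int_{[0,1]^n}\rho_g(\xi)\dd\xi\le 2^{-n}+\sum_{b\in X(g)}\omega(b).
\end{equation}
Here $X(g)=\{b:|g(b)|\ge L^{-BL}\|g\|_\infty\}$, and $\rho_g(\xi)$ is the largest integer $\rho\in[1,L]$ such that $\|Dg\|_\xi\le L^{-B\rho}\|g\|_\xi$, or $0$ if there is none.
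\end{thm}

\subsection{QUC on $\Z^n$}
Let $\Delta_{\Z^n}u(x)=\sum_{|y-x|_1=1}u(y)-2n\,u(x)$. We assume that $L\ge2$, $K\ge0$, and that $u,V:Q_L\to\C$ satisfy
\begin{equation}\label{eq:main}
 \Delta_{\Z^n}u=Vu\ \text{ on }Q_{L-1},\qquad \|V\|_\infty\le K,\qquad u(0)\ne0.
\end{equation}

\begin{thm}\label{thm:main}
There are $c_n,C_n>0$, depending only on $n$, such that \eqref{eq:main} implies
\[
 \#\{x\in Q_L:|u(x)|\ge (K+L)^{-C_nL}|u(0)|\}\ge c_nL^{\lceil n/2\rceil}.
\]
\end{thm}

\begin{thm}\label{thm:low}
There are absolute constants $c,C>0$ such that \eqref{eq:main} implies
\[
 \#\{x\in Q_L:|u(x)|\ge (K+4n)^{-CL}|u(0)|\}\ge cL^2.
\]
The same bound holds for the projection of this set to the first three coordinates.
\end{thm}

\begin{cor}\label{cor:exp}
There are $c_n,C_n>0$ such that \eqref{eq:main} implies
\[
 \#\{x\in Q_L:|u(x)|\ge (K+2)^{-C_nL}|u(0)|\}\ge c_n\frac{L^{q}}{(\log L)^{q-1}}.
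\]
\end{cor}

\begin{rmk}[Sharpness]
As in \cite{LZ22,Li26a}, take $u(x)=\prod_{j\le n/2}(-1)^{x_{2j}}\one_{\{x_{2j-1}=x_{2j}\}}$, multiplied by $t^{-|x_n|}$ with $t>1$ when $n$ is odd. It satisfies \eqref{eq:main} with $K=2n+t+1$ and is supported on $(2L+1)^q$ sites. Hence the cardinality is optimal in Theorem \ref{thm:main} for all $n$, and in Theorem \ref{thm:low} for $n=3,4$. For odd $n$, at most $(2\varepsilon L+1)(2L+1)^{q-1}$ sites have $|u|\ge t^{-\varepsilon L}$. So, up to the constant in the exponent, the threshold is optimal in Theorem \ref{thm:low} for $n=3$, and in Theorem \ref{thm:main} for odd $n$ and $K\ge L$.
\end{rmk}

\begin{rmk}
For $n\ge5$ and fixed $K$, we do not know whether $\cN(CL)\ge cL^q$. Theorem \ref{thm:main} and Corollary \ref{cor:exp} fall short of this by logarithms, in the threshold and in the cardinality respectively.
\end{rmk}

\subsection{Organization of the paper}
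Section \ref{sec:prelim} adapts the tools that we take from \cite{LSZ}. Section \ref{sec:fock} contains the uncertainty principle, and Section \ref{sec:simplex} uses it to prove Theorem \ref{thm:simplex}. Theorem \ref{thm:main} and Corollary \ref{cor:exp} follow in Section \ref{sec:main}. The proof of Theorem \ref{thm:low}, in Section \ref{sec:low}, depends only on Section \ref{sec:prelim}.

\subsection{Notations}
\begin{itemize}
\item $f\lesssim g$ means $f\le Cg$ with $C$ depending only on $n$.
\item $b!=\prod_ib_i!$, and $y_+=(|y_1|,\dots,|y_n|)$ for $y\in\Z^n$. The indicator vector of $E\subset\{1,\dots,n\}$ is $\one_E$.
\item $\partial\Delta_N^{(n)}$ is the set of points of $\Delta_N^{(n)}$ with a zero coordinate.
\item $\#X$ is cardinality, $|T|$ is the Lebesgue measure of a set $T$, and $\omega(X)=\sum_{b\in X}\omega(b)$.
\item Given an integer $R\ge1$, put $I_k=\N\cap[kR,(k+1)R)$ for $k\in\N$. For $k\in\N^n$ and $\cA\subset\N^n$ put
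\[
 I_k=\prod_iI_{k_i},\qquad I_\cA=\bigcup_{k\in\cA}I_k,\qquad p(k)=\prod_i(k_i+1)^{-1/4},\qquad p(\cA)=\sum_{k\in\cA}p(k).
\]
\end{itemize}

\section{Preliminaries}\label{sec:prelim}

\subsection{From spheres to simplices}
We use the Walsh decomposition of \cite[Section 7]{LSZ} in the following form. Fix a center $z\in\Z^n$. For a function $f$ on an $\ell^1$-ball about $z$ and $E\subset\{1,\dots,n\}$, define, wherever the sums make sense,
\[
 f_E(b)=\sum_{y:\ y_+=b+\one_E}f(z+y)\prod_{i\in E}\sgn y_i\quad(b\in\N^n),\qquad
 \sD f(x)=\sum_{\substack{|x'-x|_1=1\\ |x'-z|_1>|x-z|_1}}f(x').
\]

\begin{lem}\label{lem:walsh}
\begin{enumerate}
\item[(a)] For every $y$ there is $E\subset\{i:y_i\ne0\}$ with $|f_E(y_+-\one_E)|\ge|f(z+y)|$.
\item[(b)] For every $E$ and $b$ there is $y$ with $y_+=b+\one_E$ and $|f(z+y)|\ge2^{-n}|f_E(b)|$.
\item[(c)] $D(f_E)=(\sD f)_E$.
\end{enumerate}
\end{lem}

\begin{proof}
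By orthogonality of characters, $f(z+y)$ is the average of $f_E(y_+-\one_E)\prod_{i\in E}\sgn y_i$ over $E\subset\{i:y_i\neq0\}$. This gives (a), and (b) is clear. For (c), each $y'$ with $y'_+=b+\one_E+e_i$ is the outward neighbor in the $i$th coordinate of exactly one $y$ with $y_+=b+\one_E$. The signs of $y$ and $y'$ agree on $E$. Now sum over $y'$ and $i$.
\end{proof}

\subsection{The shell estimate}
For $a\in\N^n$ with decreasing rearrangement $a^*$, let
\[
 \Psi(a)=(|a|+1)^{1-\lfloor n/2\rfloor}\prod_{i=1}^{n-2}(a_i^*+1).
\]
The next lemma is the only result of \cite{LSZ} that we use without proof.

\begin{lem}[{\cite[Lemma 5.1]{LSZ}}]\label{lem:shell}
There is $A_n>0$ such that, if $g:\Delta_N^{(n)}\to\C$, $Dg=0$ and $g(a)\ne0$, then
\[
 \#\{\nu\in\partial\Delta_N^{(n)}:|g(\nu)|\ge \e^{-A_nN}|g(a)|\}\gtrsim\Psi(a).
\]
\end{lem}

It is stated there for real $g$, for $N\ge1$, and for any ordering of the coordinates. The complex case follows by considering $\operatorname{Re}(\overline{g(a)}g)$, and the case $N=0$ is trivial.

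\begin{lem}\label{lem:correct}
For every $g:\Delta_N^{(n)}\to\C$ there is $g^0$ with $Dg^0=0$ and $\|g-g^0\|_\infty\le n^N\|Dg\|_\infty$.
\end{lem}

\begin{proof}
Set $f=0$ on $\{b_n=0\}$, and define $f(\beta+e_n)=Dg(\beta)-\sum_{i<n}f(\beta+e_i)$ by induction on $\beta_n$. Then $Df=Dg$ and $|f(b)|\le n^{b_n}\|Dg\|_\infty$. Take $g^0=g-f$.
\end{proof}

We need a version of Lemma \ref{lem:shell} in which the weight is evaluated at the points that are found. Put $\omega_0(\nu)=1/\Psi(\nu)$ if $\nu\in\N^n$ has a zero coordinate, and $\omega_0(\nu)=0$ for all other $\nu\in\Z^n$.

\begin{lem}\label{lem:local}
We have $\sum_{|\nu|_1\le nR}\omega_0(\nu)\lesssim R^{n-q}$ for $R\ge1$. Moreover, there is $B_0=B_0(n)\ge1$ such that the following holds for $L\ge8$, $1\le R\le L$ and $N\le nR$. If $g:\Delta_N^{(n)}\to\C$ is nonzero and $\|Dg\|_\infty\le L^{-2B_0R}\|g\|_\infty$, then
\[
 \omega_0\bigl(\{\nu:|g(\nu)|\ge L^{-B_0R}\|g\|_\infty\}\bigr)\gtrsim1.
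\]
\end{lem}

\begin{proof}
Summing over $x_{n-1},\dots,x_1$ in turn gives
\[
 \sum_{m\ge x_1\ge\dots\ge x_{n-1}\ge1}(x_1\cdots x_{n-2})^{-1}=m.
\]
Since $\lfloor n/2\rfloor=n-q$, the first assertion follows.

For the second, let $\|g\|_\infty=1$. If $B_0$ is large, Lemma \ref{lem:correct} gives $g^0$ with $Dg^0=0$ and $\|g-g^0\|_\infty\le L^{-B_0R}\le\frac12$. Put
\[
 X_j=\{\nu\in\partial\Delta_N^{(n)}:|g^0(\nu)|\ge\tfrac12\e^{-jA_nN}\}.
\]
By Lemma \ref{lem:shell}, $X_1\ne\varnothing$. As $\#X_j\le(N+1)^n$, some $j$ with $1\le j\le1+n\log_2(N+1)$ satisfies $\#X_{j+1}\le2\#X_j$. Lemma \ref{lem:shell}, applied at any $\nu\in X_j$, gives $\Psi(\nu)\lesssim\#X_{j+1}\le2\#X_j$. Hence $\omega_0(X_j)\gtrsim1$. Finally $jN\lesssim R\log L$, so $\frac12\e^{-jA_nN}\ge2L^{-B_0R}$ for large $B_0$. Thus $|g|\ge L^{-B_0R}$ on $X_j$.
\end{proof}

\section{An uncertainty principle in Fock space}\label{sec:fock}

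The Fock space is the Hilbert space of entire functions of $\zeta\in\C^n$ with orthonormal basis $\varphi_b=\zeta^b/\sqrt{b!}$, $b\in\N^n$; see \cite[Chapter 1]{Fol89}. Its norm is invariant under unitary changes of variables. For $Y\subset\N^n$, let $P_Y$ be the orthogonal projection onto the closed span of $\{\varphi_b:b\in Y\}$. The Weyl operators
\[
 U_vF(\zeta)=\e^{v\cdot\zeta-\|v\|_2^2/2}F(\zeta-\bar v),\qquad v\in\C^n,
\]
are unitary. Each is the tensor product of its one-variable versions, which we denote by $W_{v_i}$. In one variable, with $\Num=\zeta\partial$ and $w$ real, the definition gives
\begin{equation}\label{eq:weyl}
 W_w^*\Num W_w=(\zeta+w)(\partial+w),\qquad W_w^*=W_{-w},\qquad W_{\e^{\ii\theta}w}=\e^{\ii\theta\Num}W_w\e^{-\ii\theta\Num}.
\end{equation}

If $F$ is homogeneous of degree $N$ and $Q$ is a polynomial of degree at most $m$, then
\begin{equation}\label{eq:bombieri}
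 \|Q\|\,\|F\|\le\|QF\|\le\binom{N+m}{m}^{1/2}\|Q\|\,\|F\|.
\end{equation}
By orthogonality it suffices to check this for homogeneous $Q$. The lower bound is then Bombieri's inequality \cite{BBEM}. The upper bound follows from $\varphi_a\varphi_b=\binom{a+b}{a}^{1/2}\varphi_{a+b}$, the identity $\sum_{|a|=j}\binom ca=\binom{|c|}j$, and Cauchy--Schwarz.

\subsection{One variable}
We first show that, outside a small part near the turning points, the matrix of $W_w$ is evenly spread.

\begin{lem}\label{lem:one}
Let $0<\delta<\frac14$, let $R\ge1$ be an integer, and let $\sqrt R\le w\le3\sqrt R$. There is an operator $G$ such that, for all $j,k,l\in\N$,
\[
 \|G\|\le C\log\frac1\delta,\qquad \|(W_w-G)\varphi_j\|^2\le C\sqrt\delta,\qquad
 \|P_{I_l}GP_{I_k}\|_{\HS}^2\le\frac{C_\delta R}{(k+1)^{1/4}(l+1)^{1/4}}.
\]
Here $C$ is absolute, $C_\delta$ depends only on $\delta$, and $\|\cdot\|_\HS$ is the Hilbert--Schmidt norm.
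\end{lem}

\begin{proof}
Fix $j$ and write $W_w\varphi_j=\sum_m\psi_m\varphi_m$. The $\psi_m$ are real and $\sum_m\psi_m^2=1$. Set $\psi_{-1}=0$.

\medskip\noindent\textbf{Step 1: a pointwise bound.}
Put $\gamma_m=w\sqrt m$ and $s_m=m+w^2-j$. By \eqref{eq:weyl}, $W_w\varphi_j$ is an eigenfunction of $(\zeta-w)(\partial-w)$ with eigenvalue $j$. Therefore
\[
 s_m\psi_m=\gamma_m\psi_{m-1}+\gamma_{m+1}\psi_{m+1}.
\]
We use a Tur\'an-type quantity, a classical device for three-term recurrences:
\[
 E_m:=\gamma_m^2(\psi_m^2+\psi_{m-1}^2)-s_m\gamma_m\psi_m\psi_{m-1}\ge(\gamma_m^2-s_m^2/4)\psi_m^2.
\]
The recurrence gives $E_m=\gamma_m^2\psi_m^2+\gamma_{m+1}^2\psi_{m+1}^2-s_m\gamma_{m+1}\psi_m\psi_{m+1}$, and so
\[
 E_{m+1}-E_m=w^2\psi_m^2-\gamma_{m+1}\psi_m\psi_{m+1}.
\]
Since $E_0=0$, summation yields $E_m\le w^2+\gamma_m$. We also have
\[
 4\gamma_m^2-s_m^2=\bigl(w^2-(\sqrt m-\sqrt j)^2\bigr)\bigl((\sqrt m+\sqrt j)^2-w^2\bigr).
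\]
Suppose $j\ge36R$, so that $w\le\sqrt j/2$, and $|\sqrt m-\sqrt j|\le(1-\delta)w$. Then the last product is at least $\delta w^2j$, while $w^2+\gamma_m\le2w\sqrt j$. Hence
\begin{equation}\label{eq:pointwise}
 \psi_m^2\le\frac8{\delta w\sqrt j}.
\end{equation}

\noindent\textbf{Step 2: the turning points carry little mass.}
Regard $m$ as a random variable with law $(\psi_m^2)$. By \eqref{eq:weyl}, the $d$th moment of $(m-j)/(w\sqrt j)$ is $\langle J^d\varphi_j,\varphi_j\rangle$, where
\[
 J=\frac{\Num-j+w^2}{w\sqrt j}+\frac{\zeta+\partial}{\sqrt j}
\]
is tridiagonal. Consider any sequence of parameters $(R,w,j)$ with $j/R\to\infty$. The entries of $J$ within distance $d$ of $(j,j)$ tend to $0$ on the diagonal and to $1$ next to it. So the moments, and hence the laws, converge to those of $2\cos\theta$ with $\theta$ uniform.

If $w\le2\delta\sqrt j$, then $|\sqrt m-\sqrt j|\ge(1-2\delta)w$ implies $|m-j|\ge2(1-3\delta)w\sqrt j$. The probability that $|\cos\theta|\ge1-3\delta$ is $O(\sqrt\delta)$. Thus there is an integer $k_0=k_0(\delta)\ge36$ such that
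\begin{equation}\label{eq:edge}
 \sum_{m:\ |\sqrt m-\sqrt j|\ge(1-2\delta)w}\psi_m^2\le C\sqrt\delta\qquad\text{whenever }j\ge k_0R.
\end{equation}

\noindent\textbf{Step 3: the operator $G$.}
Let $\chi(s)$ equal $1$ for $|s|\le1-2\delta$, equal $0$ for $|s|\ge1-\delta$, and be affine in between. Then $\chi(s)=\int\hat\chi(\tau)\e^{\ii\tau s}\dd\tau$ with $|\hat\chi(\tau)|\le C\min(1,|\tau|^{-1},\delta^{-1}\tau^{-2})$. Hence
\[
 G'=\int\hat\chi(\tau)\,\e^{\ii\tau\sqrt\Num/w}\,W_w\,\e^{-\ii\tau\sqrt\Num/w}\dd\tau
\]
has norm $O(\log(1/\delta))$. Its $(m,j)$ entry is $\chi((\sqrt m-\sqrt j)/w)\psi_m$. Define $G\varphi_j=W_w\varphi_j$ for $j<k_0R$, and $G\varphi_j=G'\varphi_j$ otherwise. Then $\|G\|\le1+\|G'\|$, and the second bound follows from \eqref{eq:edge}.

It remains to estimate the blocks. If $k\ge k_0$, the nonzero entries of $P_{I_l}GP_{I_k}$ have $m\le9j/4$, so the block vanishes unless $l\le3k$. By \eqref{eq:pointwise}, its squared Hilbert--Schmidt norm is at most $8R/(\delta\sqrt k)$. If $k<k_0$ and $j\in I_k$, then $\sum_m(m+R)\psi_m^2=j+w^2+R\le(k_0+10)R$. In this case the squared norm is at most $(k_0+10)R/(l+1)$.
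\end{proof}

\subsection{Several variables}
The next proof uses the Hilbert--Schmidt argument of Donoho and Stark \cite{DoSt89}. Averaging over a phase removes the turning points.

\begin{prop}\label{prop:UP}
There is $\eta=\eta(n)>0$ with the following property. Let $R\ge1$ be an integer, $v\in[\sqrt R,3\sqrt R]^n$, and $Y=I_\cA$ with $\cA\subset\N^n$ finite. Let $\cV$ be a finite-dimensional subspace of the Fock space such that
\[
 \|P_{Y^c}Uf\|\le\eta\|f\|\qquad\text{for all }f\in\cV\text{ and }U\in\{\mathrm{Id}\}\cup\{U_{\e^{\ii\theta}v}:\theta\in\mathbb R\}.
\]
Then $\dim\cV\lesssim R^np(\cA)^2$.
\end{prop}

\begin{proof}
Let $G_i$ be given by Lemma \ref{lem:one} for $w=v_i$, and let $\Gamma=C\log(1/\delta)\ge1$ bound their norms. Put $U^\theta=U_{\e^{\ii\theta}v}$ and $G^\theta=\bigotimes_i\e^{\ii\theta\Num}G_i\e^{-\ii\theta\Num}$. Let $Z_i^\theta$ be the operator $\e^{\ii\theta\Num}(W_{v_i}-G_i)\e^{-\ii\theta\Num}$ acting on the $i$th variable. Telescoping gives
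\[
 \|(U^\theta-G^\theta)f\|\le\Gamma^{n-1}\sum_i\|Z_i^\theta f\|.
\]
Expand $f=\sum_j\varphi_j(\zeta_i)f_j$, with $f_j$ independent of $\zeta_i$. By Parseval's identity in $\theta$,
\[
 \frac1{2\pi}\int_0^{2\pi}\|Z_i^\theta f\|^2\dd\theta=\sum_j\|(W_{v_i}-G_i)\varphi_j\|^2\|f_j\|^2\le C\sqrt\delta\,\|f\|^2.
\]
Fix $\delta=\delta(n)$ so small that $Cn^2\Gamma^{2n-2}\sqrt\delta\le1/16$, and put $\eta=\Gamma^{-n}/4$.

Let $\Pi$ be the orthogonal projection onto $\cV$, and $r=\dim\cV$. Summing over an orthonormal basis of $\cV$, we find $\theta$ with $\|(U^\theta-G^\theta)\Pi\|_\HS\le\sqrt r/4$. For this $\theta$,
\[
 \|P_YG^\theta P_Y\|_\HS\ge\|P_YU^\theta\Pi\|_\HS-\|(U^\theta-G^\theta)\Pi\|_\HS-\Gamma^n\|P_{Y^c}\Pi\|_\HS\ge\frac{\sqrt r}4.
\]
On the other hand, Lemma \ref{lem:one} gives
\[
 \|P_YG^\theta P_Y\|_\HS^2=\sum_{k,l\in\cA}\prod_i\|P_{I_{l_i}}G_iP_{I_{k_i}}\|_\HS^2\lesssim R^np(\cA)^2.\qedhere
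\]
\end{proof}

\subsection{Almost translation-invariant polynomials}
We apply Proposition \ref{prop:UP} to the polynomial multiples of a single function. A dimension count in a similar spirit, for exact supports of harmonic functions, appears in \cite{Wang26}.

\begin{prop}\label{prop:boxes}
There is $B_1=B_1(n)\ge1$ such that the following holds. Let $1\le R\le L$ be an integer, $v\in[\sqrt R,3\sqrt R]^n$, and $Y=I_\cA$ with $\cA$ finite. Let $F\ne0$ be homogeneous of degree $N\le L$, and suppose that
\[
 \Bigl\|\sum_iv_i\partial_iF\Bigr\|\le\varepsilon\|F\|,\qquad\|P_{Y^c}F\|\le\varepsilon\|F\|,\qquad\text{where }\varepsilon=(2L/R)^{-B_1R}.
\]
Then $p(\cA)\gtrsim1$.
\end{prop}

\begin{proof}
Let $\|F\|=1$. Choose real orthonormal coordinates, the first of which is $s=v\cdot\zeta/\|v\|_2$. Let $H$ be the part of $F$ that does not involve $s$. Since $\|v\|_2\ge1$, we have $\|F-H\|\le\|\partial_sF\|\le\varepsilon$. Thus $\|H\|\ge\frac12$ and $\|P_{Y^c}H\|\le2\varepsilon$. Put
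\[
 \cV=\{QH:\deg Q\le R\},\qquad\text{so that}\quad\dim\cV\ge R^n/n!.
\]

Let $f=QH\in\cV$, and let $U$ be the identity or some $U_{\e^{\ii\theta}v}$. Since $H$ is invariant under translation by complex multiples of $v$, we have $Uf=(UQ)H$. The degree of $f$ in $s$ is at most $R$, and $U$ acts only on the variable $s$. Therefore
\[
 \|\partial_sUf\|\le\|\partial_sf\|+\|v\|_2\|f\|\le4\sqrt{nR}\,\|f\|.
\]
Fix an integer $t=t(n)\ge2$ with $4\sqrt{n/(t-1)}\le\eta/2$. The degree of $Uf$ in the variables other than $s$ is at most $N+R$. So its terms of total degree above $N+tR$ have degree above $(t-1)R$ in $s$, and their sum has norm at most $\eta\|f\|/2$.

The remaining terms sum to $Q'H$, where $Q'$ is the Taylor polynomial of $UQ$ of degree $tR$. By \eqref{eq:bombieri}, $\|Q'\|\le\|Q\|\le2\|f\|$, and
\[
 \|Q'P_{Y^c}H\|\le4\varepsilon\binom{L+tR}{tR}^{1/2}\|f\|\le4\varepsilon\,(2\e L/R)^{tR/2}\|f\|\le\frac\eta2\|f\|
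\]
if $B_1$ is large. All monomials of $Q'P_YH$ have exponents in $I_{\cA'}$, where $\cA'=\cA+\{0,\dots,t\}^n$. Hence Proposition \ref{prop:UP} applies to $\cV$ and $\cA'$, and gives $p(\cA')\gtrsim1$. Finally, $p(\cA')\le(t+1)^np(\cA)$.
\end{proof}

\section{Proof of Theorem \ref{thm:simplex}}\label{sec:simplex}

For a single $\xi$, Proposition \ref{prop:boxes} produces about $(L/R)^{n/4}$ boxes in the bulk of the simplex. We show that varying $\xi$ essentially squares this number. Since $L\ge8$, we have
\begin{equation}\label{eq:ratio}
 L^{-1}\mu_\xi(b)\le\mu_\xi(b+e_i)\le\mu_\xi(b)\qquad(|b|<L,\ \xi\in[0,1]^n).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:simplex}]
Put $B_2=2B_0+2B_1+7n$ and $B=2B_2$, and let
\[
 \Xi_R=\{\xi\in[0,1]^n:\|Dg\|_\xi\le L^{-B_2R}\|g\|_\xi\}.
\]
Fix $R\in\{1,2,4,\dots\}$ with $R\le L$, and put
\[
 M=L/R,\qquad\Theta=(B_1+3n)R\log(2M).
\]
We have $(2M)^R\ge L$, by concavity of $R\log(2L/R)$ on $[1,L]$. Also $2\le2M\le L^2$. It follows that
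\begin{equation}\label{eq:theta}
 L^n\e^{nR-\Theta}\le(2M)^{-B_1R},\qquad\e^{\Theta+nR}\le L^{B_2R}.
\end{equation}

Extend $g$ by zero to $\N^n$. We consider only those $k\in\N^n$ for which $g\not\equiv0$ on $I_k$; they satisfy $|k|\le M$. Define
\begin{gather*}
 \ell_k(\xi)=\log\max_{b\in I_k}\frac{|g(b)|}{\sqrt{b!}}-Rk\cdot\xi,\qquad h(\xi)=\max_k\ell_k(\xi),\\
 \cA(\xi)=\{k:\ell_k(\xi)\ge h(\xi)-\Theta\}.
\end{gather*}
For $\xi\in[0,1]^n$,
\begin{equation}\label{eq:compare}
 \e^{\ell_k(\xi)-nR}\le\max_{b\in I_k}|g(b)|\mu_\xi(b)\le\e^{\ell_k(\xi)},\qquad \e^{h(\xi)-nR}\le\|g\|_\xi\le\e^{h(\xi)}.
\end{equation}
The key sets are
\[
 T_k=\bigl\{\xi\in[0,1]^n:k\in\cA(\xi),\ \|Dg\|_\xi\le L^{-B_2R}\e^{\ell_k(\xi)-nR}\bigr\}.
\]
After taking logarithms, $T_k$ is defined by finitely many affine inequalities, so it is convex. By \eqref{eq:theta} and \eqref{eq:compare},
\begin{equation}\label{eq:Tk}
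 \{\xi\in\Xi_{2R}:k\in\cA(\xi)\}\subset T_k\subset\Xi_R.
\end{equation}

\noindent\textbf{Step 1: each $\xi\in\Xi_{2R}$ lies in many of the $T_k$.}
Given such a $\xi$, put $F=\sum_bg(b)\mu_\xi(b)\varphi_b$, $v_i=\sqrt R\,\e^{\xi_i}$ and $Y=I_{\cA(\xi)}$. Then $\|F\|\ge\|g\|_\xi$ and
\[
 \sum_iv_i\partial_iF=\sqrt R\sum_\beta Dg(\beta)\mu_\xi(\beta)\varphi_\beta.
\]
The simplices involved have at most $L^{2n-2}$ points. Hence
\[
 \Bigl\|\sum_iv_i\partial_iF\Bigr\|\le L^{n-2B_2R}\|F\|,\qquad\|P_{Y^c}F\|\le L^n\e^{nR-\Theta}\|F\|.
\]
By \eqref{eq:theta}, Proposition \ref{prop:boxes} gives $p(\cA(\xi))\gtrsim1$. Integrating and using \eqref{eq:Tk}, we obtain
\begin{equation}\label{eq:step1}
 |\Xi_{2R}|\lesssim\sum_kp(k)|T_k|.
\end{equation}

\noindent\textbf{Step 2: the $T_k$ are small.}
The argument here resembles Alexandrov's estimate for sections of a convex function. Suppose $|T_k|>0$. By John's ellipsoid theorem, $T_k\supset\xi_k+O_k$ for some point $\xi_k$ and some ellipsoid $O_k$, centered at $0$, with $|O_k|\gtrsim|T_k|$. Let $\xi\in\xi_k+\frac12O_k$, $y\in\frac12O_k$ and $l\in\cA(\xi)$. Since $\xi+y\in T_k$,
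\[
 (\ell_l-\ell_k)(\xi+y)\le\Theta,\qquad(\ell_l-\ell_k)(\xi)\ge-\Theta.
\]
Thus $R(k-l)\cdot y\le2\Theta$. In other words, $k-l\in(4\Theta/R)O_k^\circ$, where $O_k^\circ$ is the polar ellipsoid. This dilate contains $[-1,1]^n$, because $O_k\subset[-\frac12,\frac12]^n$ and $\Theta\ge nR$. So the number of its lattice points is at most $2^n$ times its volume. As $|O_k||O_k^\circ|$ depends only on $n$,
\[
 \#\cA(\xi)\lesssim\frac{(\log2M)^n}{|T_k|}\qquad\text{for }\xi\in\xi_k+\tfrac12O_k.
\]
It follows that $|T_k|^2\lesssim(\log2M)^n\int_{T_k}(\#\cA(\xi))^{-1}\dd\xi$. A point $\xi$ lies in at most $\#\cA(\xi)$ of the sets $T_k$, and these are contained in $\Xi_R$. Therefore
\begin{equation}\label{eq:step2}
 \sum_k|T_k|^2\lesssim(\log2M)^n|\Xi_R|.
\end{equation}

\noindent\textbf{Step 3: counting near one box.}
Put $\omega_{R,k}(b)=\omega_0(b-Rk)\one_{\{|b-Rk|_1\le nR\}}$. We claim that
\begin{equation}\label{eq:step3}
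 \omega_{R,k}(X(g))\gtrsim1\qquad\text{if }T_k\ne\varnothing.
\end{equation}
Take $\xi\in T_k$, and let $a\in I_k$ maximize $|g|\mu_\xi$ on $I_k$. Put $N'=N-R|k|\le nR$, and $g'(\nu)=g(Rk+\nu)$ for $\nu\in\Delta^{(n)}_{N'}$. For $\beta\in\Delta^{(n)}_{N'-1}$, \eqref{eq:ratio} gives $\mu_\xi(Rk+\beta)\ge L^{-nR}\mu_\xi(a)$. By \eqref{eq:compare} and the definition of $T_k$,
\[
 \|Dg'\|_\infty\le L^{(n-B_2)R}|g(a)|\le L^{-2B_0R}\|g'\|_\infty.
\]
Moreover,
\[
 \|g'\|_\infty\ge|g(a)|\mu_\xi(a)\ge\e^{-\Theta-nR}\|g\|_\xi\ge L^{-(B_2+1)L}\|g\|_\infty.
\]
Since $B_0+B_2+1\le B$, Lemma \ref{lem:local} applied to $g'$ proves \eqref{eq:step3}.

\medskip\noindent\textbf{Step 4: summing over the scales.}
The weight
\[
 \omega_R=(\log2M)^n\sum_{k\in\N^n,\ |k|\le M}p(k)^2\omega_{R,k}
\]
does not depend on $g$. By Lemma \ref{lem:local}, its total mass is $\lesssim(\log2M)^nM^{n/2}R^{n-q}$. Combining \eqref{eq:step1}, \eqref{eq:step2} and \eqref{eq:step3} with Cauchy--Schwarz gives $|\Xi_{2R}|^2\lesssim|\Xi_R|\,\omega_R(X(g))$. Hence, for some $C'=C'(n)$,
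\[
 |\Xi_{2R}|\le2^{-n-2}|\Xi_R|+C'\omega_R(X(g)).
\]
Multiply by $R$ and sum over dyadic $R\le L$. The sum $\Sigma=\sum_RR|\Xi_{2R}|$ satisfies
\[
 \Sigma\le2^{-n-2}(1+2\Sigma)+C'\sum_RR\,\omega_R(X(g)).
\]
If $R\le\rho_g(\xi)<2R$, then $\xi\in\Xi_{2R}$. So $\int\rho_g\le2\Sigma$, and \eqref{eq:simplex} holds with $\omega=4C'\sum_RR\,\omega_R$. Finally,
\[
 \sum_b\omega(b)\lesssim L^{n-q+1}\sum_R\Bigl(\log\frac{2L}R\Bigr)^n\Bigl(\frac LR\Bigr)^{q-1-n/2}\lesssim L^{n-q+1},
\]
because $q-1-n/2\le-1/2$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

We apply Theorem \ref{thm:simplex} to all spheres about a center, and then average over the center as in \cite[Section 7]{LSZ}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
The origin is always counted, so we may assume $L\ge8$. Normalize $u(0)=1$. With $B$ from Theorem \ref{thm:simplex}, put
\[
 \Lambda=K+L,\qquad A=3n+2B+2,\qquad S=\{x\in Q_L:|u(x)|\ge\Lambda^{-2AL}\}.
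\]
Let $Z=\{z\in\Z^n:|z|_1\le L/2\}$. If $S$ contains half of $Z$, we are done. So assume $\#(Z\setminus S)\gtrsim L^n$.

Fix $z\in Z\setminus S$ and put $r_0=|z|_1$. The $\ell^1$-ball of radius $r_0$ about $z$ lies in $Q_L$, and that of radius $r_0-1$ lies in $Q_{L-1}$. For $1\le r\le r_0$ and $\#E\le r$, let $g_{r,E}$ be the restriction of $u_E$ to $\Delta^{(n)}_{r-\#E}$. Let $\mathcal G$ be the set of pairs $(r,E)$ with $\|g_{r,E}\|_\infty\ge\Lambda^{-AL}$. We claim that
\begin{equation}\label{eq:gain}
 \sum_{(r,E)\in\mathcal G}\rho_{g_{r,E}}(\xi)\ge L\qquad\text{for every }\xi\in[0,1]^n.
\end{equation}

Suppose that this fails for some $\xi$, and define
\[
 m_r=\max\Bigl\{\Lambda^{-AL},\ \max_{|x-z|_1\le r}|u(x)|\,\mu_\xi((x-z)_+)\Bigr\}.
\]
Then $m_0=\Lambda^{-AL}$, and taking $x=0$ gives $m_{r_0}\ge\Lambda^{-L}$. Consider an $r$ with $m_r>m_{r-1}$. The maximum defining $m_r$ is attained at distance exactly $r$ from $z$. By Lemma \ref{lem:walsh}(a) and \eqref{eq:ratio}, some $g=g_{r,E}$ has $\|g\|_\xi\ge m_r$. In particular, $(r,E)\in\mathcal G$.

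For $|x-z|_1=r-1$, the equation says that $\sD u(x)$ equals $(2n+V(x))u(x)$ minus the sum of $u$ over the inward neighbors of $x$. There are at most $n$ of these. Lemma \ref{lem:walsh}(c) and \eqref{eq:ratio} therefore give
\[
 \|Dg\|_\xi\le2^n(3n+K)L^nm_{r-1}\le\Lambda^{3n}m_{r-1}.
\]
Since $\rho_g(\xi)<L$, we also have $\|g\|_\xi\le L^{B(\rho_g(\xi)+1)}\|Dg\|_\xi$. Thus
\[
 m_r\le\Lambda^{3n+B+B\rho_g(\xi)}m_{r-1}.
\]
Multiplying these inequalities gives $m_{r_0}\le\Lambda^{(3n+2B-A)L}=\Lambda^{-2L}$, a contradiction. This proves \eqref{eq:gain}.

Now integrate \eqref{eq:gain} and apply Theorem \ref{thm:simplex}. As $\#\mathcal G\le2^nL/2$, we get
\[
 \sum_{(r,E)\in\mathcal G}\omega(X(g_{r,E}))\ge L/2.
\]
Let $(r,E)\in\mathcal G$ and $b\in X(g_{r,E})$. By Lemma \ref{lem:walsh}(b), there is $x$ with $(x-z)_+=b+\one_E$ and $|u(x)|\ge2^{-n}L^{-BL}\Lambda^{-AL}$. Hence $x\in S$. The pair $(x,E)$ determines $(r,E,b)$. Extend $\omega$ by zero to $\Z^n$ and put $\tilde\omega(y)=\sum_E\omega(y_+-\one_E)$. We have shown that
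\[
 \sum_{x\in S}\tilde\omega(x-z)\ge L/2\qquad\text{for every }z\in Z\setminus S.
\]
The total mass of $\tilde\omega$ is at most $4^n\sum_b\omega(b)\lesssim L^{n-q+1}$. Summing over $z$ gives $L^{n+1}\lesssim L^{n-q+1}\#S$, that is, $\#S\gtrsim L^q$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:exp}]
We may assume that $L$ is large. We use the cone property \cite[Section 2]{LZ22}: the equation at $x+e_1$ yields a point $x'$ with
\[
 x_1'\ge x_1+1,\qquad|x'-x|_1\le2,\qquad|u(x')|\ge|u(x)|/(K+4n).
\]
Iterating from $0$, we find points $x^j\in Q_{L/2}$, $0\le j\le L/4$, with strictly increasing first coordinates and $|u(x^j)|\ge(K+4n)^{-L}|u(0)|$. Let $\ell=\lfloor L/\log L\rfloor$. The cubes $x^j+Q_\ell$, with $j$ divisible by $3\ell$, are disjoint and lie in $Q_L$. There are $\gtrsim\log L$ of them. Apply Theorem \ref{thm:main} in each cube, and note that $(K+\ell)^\ell\le(K+2)^\ell\ell^\ell\le(K+2)^{3L}$. This gives $\gtrsim\ell^q\log L$ points above the required threshold.
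\end{proof}

\section{Proof of Theorem \ref{thm:low}}\label{sec:low}

The norms $\|\cdot\|_\xi$ cost a power of $L$ on each sphere. Here we replace them by a weight which forces the maximum of $u$ to lie next to a fixed coordinate plane. A covering argument then selects a plane along which the jumps are bounded on average. All constants in this section are absolute.

\subsection{Two lemmas}

\begin{lem}\label{lem:triangle}
There are $c_0>0$ and $B_3\ge1$ such that, if $g:\Delta_N^{(3)}\to\C$, $g(a)\ne0$ and $\|Dg\|_\infty\le\e^{-2B_3N}|g(a)|$, then
\[
 \#\{\nu\in\partial\Delta_N^{(3)}:|g(\nu)|\ge\e^{-B_3N}|g(a)|\}\ge c_0(N+1).
\]
\end{lem}

\begin{proof}
We may assume $N\ge1$ and $g(a)=1$. For large $B_3$, Lemma \ref{lem:correct} gives $g^0$ with $Dg^0=0$ and $\|g-g^0\|_\infty\le\e^{-B_3N}\le\frac14\e^{-A_3N}$. Apply Lemma \ref{lem:shell} to $g^0$, noting that $\Psi(a)\ge(N+1)/3$ in dimension three.
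\end{proof}

Call a set $\{y\in\Z^3:\sigma\cdot y=j\}$, with $\sigma\in\{\pm1\}^3$ and $j\in\Z$, a \emph{diagonal plane}. For a finite set $S\subset\Z^3$, a diagonal plane $\Pi$ and $h\in\Z$, let $\rho_\Pi(h)$ be the largest $\rho\in\N$ such that
\[
 \#\{y\in S\cap\Pi:|y_1-h|\le7\rho\}\ge c_0\rho^2/48.
\]

\begin{lem}\label{lem:vitali}
$\sum_\Pi\sum_{h\in\Z}\rho_\Pi(h)\le C\,\#S$.
\end{lem}

\begin{proof}
Fix $\Pi$. Consider the finitely many intervals $[h-7\rho_\Pi(h),h+7\rho_\Pi(h)]$ with $\rho_\Pi(h)\ge1$. As in the Vitali covering lemma, select a disjoint subfamily greedily, in order of decreasing length. Denote its centers by $h_i$, and put $\rho_i=\rho_\Pi(h_i)$. Every $h$ with $\rho_\Pi(h)\ge1$ satisfies $\rho_\Pi(h)\le\rho_i$ and $|h-h_i|\le14\rho_i$ for some $i$. Therefore
\[
 \sum_h\rho_\Pi(h)\le29\sum_i\rho_i^2\le C\,\#(S\cap\Pi).
\]
Each point lies in four diagonal planes, so the lemma follows by summing over $\Pi$.
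\end{proof}

\subsection{Bounding the jumps}

\begin{proof}[Proof of Theorem \ref{thm:low}]
Normalize $u(0)=1$, and write $x=(x',x'')\in\Z^3\times\Z^{n-3}$. Put
\[
 \kappa=K+4n,\qquad B_4=12B_3+6,\qquad\tau=\kappa^{-(B_4+2)L},
\]
and let $S=\{x':x\in Q_L,\ |u(x)|\ge\tau\}\subset\Z^3$. We assume that $\#S\le\delta L^2$ and derive a contradiction for small $\delta$.

\medskip\noindent\textbf{Step 1: choosing the center.}
For $z\in\Z^3$ and $r\ge0$, let
\[
 d_r(z)=\#\{y\in S:|y-z|_1=r,\ \min_i|y_i-z_i|\le1\}.
\]
For each $r$, a given $y$ is counted for $O(r+1)$ centers $z$. Average over $|z|_\infty\le L/6$, where only $r\le4L$ can contribute, and use Lemma \ref{lem:vitali}. We find a center $z$ in this cube such that, with $d_r=d_r(z)$,
\begin{equation}\label{eq:center}
 \sum_{r\ge0}\frac{d_r}{r+1}+\frac1L\sum_\Pi\rho_\Pi(z_1)\le\frac{C\,\#S}{L^2}\le C\delta.
\end{equation}
In particular $d_0=0$, so $z\notin S$. Put $r_0=|z|_1\le L/2$ and
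\begin{gather*}
 \Omega_r=\{x:|x'-z|_1\le r,\ |x'-z|_1+|x''|_1\le r_0\}\subset Q_L,\\
 m_r=\max\Bigl\{\tau,\ \max_{x\in\Omega_r}|u(x)|\kappa^{-|x_1-z_1|}\Bigr\}.
\end{gather*}
Then $m_0=\tau$ and $m_{r_0}\ge\kappa^{-L}$.

Write $\Pi(\sigma,r)=\{y\in\Z^3:\sigma\cdot(y-z)=r\}$. We claim that, for $1\le r\le r_0$ and every integer $\rho\ge1$,
\begin{equation}\label{eq:jump}
 m_r\ge\kappa^{B_4\rho}m_{r-1}\quad\Longrightarrow\quad\rho\le t_r:=\frac{2d_r}{c_0}+\sum_{\sigma\in\{\pm1\}^3}\rho_{\Pi(\sigma,r)}(z_1).
\end{equation}
This claim finishes the proof. Indeed, it gives $m_r\le\kappa^{B_4(1+t_r)}m_{r-1}$. The planes $\Pi(\sigma,r)$ with $r\ge1$ are distinct, so \eqref{eq:center} gives $\sum_{r=1}^{r_0}t_r\le L/2$ for small $\delta$. Hence $m_{r_0}\le\kappa^{B_4L}\tau=\kappa^{-2L}$, a contradiction.

\medskip\noindent\textbf{Step 2: locating the maximum.}
Assume the hypothesis of \eqref{eq:jump}. Then $m_r$ is attained at some $x\in\Omega_r$ with $|x'-z|_1=r$.

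Suppose that $|x_1-z_1|\ge2$, and let $\tilde x$ be the neighbor of $x$ whose first coordinate is closer to $z_1$. Then $\tilde x\in Q_{L-1}$. The point $\tilde x$ and its neighbors other than $x$ all lie in $\Omega_r$, and their first coordinates are strictly closer to $z_1$ than $x_1$ is. By the equation at $\tilde x$, one of them has $|u|\ge|u(x)|/(\kappa-1)$. This contradicts the maximality of $x$. Hence $|x_1-z_1|\le1$.

Let $f=u(\cdot,x'')$, a function of three variables. If $|y-z|_1=r-1$, the equation at $(y,x'')$ expresses $\sD f(y)$ through values of $u$ in $\Omega_{r-1}$. These are taken at points whose first coordinate is within $|y_1-z_1|$ of $z_1$. Thus
\[
 |\sD f(y)|\le\kappa^{1+|y_1-z_1|}m_{r-1}.
\]
Apply Lemma \ref{lem:walsh} in dimension three. We obtain $E\subset\{1,2,3\}$, the function $g=f_E$ on $\Delta_N^{(3)}$ with $N=r-\#E$, and a point $a\in\Delta_N^{(3)}$, such that
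\begin{equation}\label{eq:g}
 a_1\le1,\qquad|g(a)|\ge m_r,\qquad|Dg(\beta)|\le\kappa^{3+\beta_1}m_{r-1}.
\end{equation}
Call $b\in\Delta_N^{(3)}$ \emph{large} if $|g(b)|\ge8\tau$. By Lemma \ref{lem:walsh}(b), each large $b$ gives a point $y(b)\in S$ with $(y(b)-z)_+=b+\one_E$, and these points are distinct. In particular, at most $d_r$ large points have a zero coordinate.

\medskip\noindent\textbf{Step 3: nested triangles.}
For integers $s$ with $\rho\le s<2\rho$, let
\[
 \mathcal T_s=\{b\in\Delta_N^{(3)}:b_i\ge\max(a_i-s,0)\text{ for }i=1,2,3\}.
\]
This set contains $a$. It is a translate of $\Delta^{(3)}_{N_s}$, where $N_s=\sum_i\min(a_i,s)\le6\rho-3$. Since $a_1\le1$, we have $b_1\le6\rho-3$ on $\mathcal T_s$. By \eqref{eq:g}, the restriction of $g$ to $\mathcal T_s$ satisfies
\[
 |Dg|\le\kappa^{(6-B_4)\rho}|g(a)|\le\e^{-2B_3N_s}|g(a)|.
\]
Also $\e^{-B_3N_s}|g(a)|\ge\kappa^{(B_4-6B_3)\rho}\tau\ge8\tau$. So Lemma \ref{lem:triangle} gives at least $c_0(N_s+1)$ large points on the boundary of $\mathcal T_s$.

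If all $a_i<\rho$, then $\mathcal T_\rho=\Delta_N^{(3)}$, and $d_r\ge c_0(N+1)\ge c_0(r+1)/4$. This contradicts \eqref{eq:center} for small $\delta$. Hence $N_s\ge\rho$ for every $s$.

If $d_r\ge c_0\rho/2$, then \eqref{eq:jump} holds. Otherwise each $\mathcal T_s$ has at least $c_0\rho/2$ large boundary points with no zero coordinate. Such a point has $b_i=a_i-s$ for some $i$, so it occurs for at most three values of $s$. This gives at least $c_0\rho^2/6$ distinct large points. The corresponding points $y(b)$ lie on the eight planes $\Pi(\sigma,r)$ and satisfy $|y(b)_1-z_1|\le7\rho$. One of these planes contains at least $c_0\rho^2/48$ of them, so $\rho\le\rho_{\Pi(\sigma,r)}(z_1)$ for some $\sigma$. This proves \eqref{eq:jump}.
\end{proof}

\end{document}
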